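\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\M}{\mathfrak M}
\newcommand{\Mb}{\overline{\mathfrak M}}
\newcommand{\N}{\mathfrak N}
\newcommand{\MZV}{\mathcal Z}
\newcommand{\Per}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Cu}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\Cat}{\mathsf C}
\newcommand{\pt}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\RG}{\mathrm R\Gamma}
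\newcommand{\MT}{\mathrm{MT}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DTM}{\mathrm{DTM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Be}{\mathrm{B}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Periods of the moduli spaces $\Mb_{g,n}$ in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\sc Contents.}\end{center}
\noindent
1. Introduction\\
2. Boundary strata of $\Mb_{g,n}$ and of its blow-ups\\
3. Chow groups of the good strata\\
4. Mixed Tate motives and the cusp form of weight 12\\
5. Logarithmic strata and a finiteness theorem\\
6. The periods of $\Mb_{g,n}$\\
7. Bibliography

\section{Introduction}

Fix $g,n\geq 0$ with $2g-2+n>0$, and put $\ell=3g-3+n$. The stack $\Mb_{g,n}$ of stable curves is smooth and proper over $\Z$, of relative dimension $\ell$, and its boundary has normal crossings. Choose two unions $A,B$ of irreducible components of the boundary, with no component in common, and write
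\begin{equation}\label{group}
H^k(\Mb_{g,n};A,B)=H^k(\Mb_{g,n}\backslash A,\ B\backslash A)\ .
\end{equation}
A \emph{period of degree $k$} is a number
$$I=\int_\sigma\omega\ ,$$
where $\omega$ is a class in the algebraic de Rham realisation of (\ref{group}) over $\Q$, and $\sigma$ is a rational relative $k$-cycle. When $k=\ell$, one may take for $\omega$ any algebraic $\ell$-form over $\Q$ with poles along $A$.

Let $\MZV_w\subset\C$ be the $\Q$-vector space spanned by the numbers
$$(2\pi i)^a\,\zeta(n_1,\ldots,n_r)=(2\pi i)^a\sum_{0<k_1<\ldots<k_r}k_1^{-n_1}\cdots k_r^{-n_r}\ ,$$
where $a,r\geq0$, $n_i\geq1$, $n_r\geq2$, and the weight $a+n_1+\ldots+n_r$ is at most $w$. Goncharov and Manin [G-M] conjectured, and Brown [Br1, theorem 1.1] proved, that $I\in\MZV_\ell$ when $g=0$ and $k=\ell$. We extend this theorem to curves of every genus.

\begin{thm}\label{thmA}
Suppose that one of the following holds:
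\begin{enumerate}
\item[(a)] $g=0$, or $3g+2n\leq24$;
\item[(b)] $g=1$ and $\min(k,2\ell-k)\leq10$;
\item[(c)] $g\geq2$ and $\min(k,2\ell-k)\leq11$.
\end{enumerate}
Then $I$ lies in $\MZV_{\min(k,\ell)}$.
\end{thm}

This is the whole range, in the following sense. Boundary divisors can cross themselves in positive genus, so it is natural to allow blow-ups. Call \emph{model} of $\M_{g,n}$ a stack $X$ obtained from $\Mb_{g,n}$ by a finite, possibly empty, sequence of blow-ups along smooth closures of boundary strata. Define $H^k(X;A,B)$ as in (\ref{group}). Theorem \ref{thmA} holds on every model, and it has a converse.

\begin{thm}\label{thmB}
For each triple $(g,n,k)$ the following are equivalent:
\begin{enumerate}
\item one of the conditions {\rm (a), (b), (c)} holds;
\item $H^k(X;A,B)$ is a mixed Tate motive over $\Z$, for all models $X$ and all $A,B$;
\item $H^k(X;A,B)$ has only even weights, for all models $X$ and all $A,B$.
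\end{enumerate}
\end{thm}

Brown's theorem implies that the genus zero periods of degree $\ell$ lie in one finite-dimensional space. This remains true when $g$ and $n$ are both unbounded, in every degree. Let $\Per_k\subset\C$ be the $\Q$-span of the periods of degree at most $k$ of the groups (\ref{group}), where $g$, $n$, $A$ and $B$ all vary.

\begin{thm}\label{thmC}
The space $\Per_k$ is finite-dimensional for every $k$. One has
$$\Per_k=\MZV_k\quad\hbox{for }k\leq10\ ,\qquad \Per_{11}=\MZV_{11}+\Per_\Delta\ ,$$
where $\Per_\Delta$ is spanned by the four entries of a period matrix of $M_\Delta=H^{11}(\Mb_{1,11})$, that is, by the periods and quasi-periods of the cusp form $\Delta$ of weight $12$.
\end{thm}

Here is the method in outline. The open strata of $\Mb_{g,n}$ have no compactly supported cohomology in low degree. A cycle of dimension $k$ can therefore be pushed into a neighbourhood of the locus of curves having at most $k$ components other than three-pointed spheres, each of bounded type. For $k\leq10$ these components have moduli spaces with Tate motives, and so the neighbourhood has a mixed Tate motive, even though $\Mb_{g,n}$ need not. For $k=11$ one new kind of stratum appears, and its contribution can be split off. For arbitrary $k$, the neighbourhoods for all $g$ and $n$ are assembled from a single diagram, which has a Noetherian property.

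\subsection{General overview}
In genus zero, Brown's theorem has been refined by Banks, Panzer and Pym [BPP], who obtain integrality statements for logarithmic forms. Tosi [Tos] has extended it to a class of hyperplane arrangements. Brown [Br2] later proved that multiple zeta values and $(2\pi i)^{\pm1}$ generate the periods of all mixed Tate motives over $\Z$. We use this last result, so our work consists in producing such motives.

In higher genus, much is known about the graded pieces for the weight filtration. Canning, Larson, Payne and Willwacher [CLPW, theorem 1.5] proved that the cohomology of $\M_{g,n}$ is of Tate type if and only if (a) holds; see [P-W] for the corresponding statement on point counts. Canning, Larson and Payne computed $H^{11}(\Mb_{g,n})$ [CLP1]. They also showed that for fixed $k$ only finitely many simple Hodge structures occur in the groups $H^k(\Mb_{g,n})$ [CLP2, corollary 1.4].

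These results are the closest to ours. They do not determine periods, which depend on the extensions between the graded pieces: at the level of realisations, an extension of $\Q(-j)$ by $\Q(0)$ can have any complex number as a period. The theorems above control these extensions. For those finitely many $(g,n)$ of positive genus for which Belorousski [Bel] and Canning and Larson [CL1] show that the Chow ring of $\Mb_{g,n}$ and of its closed strata is tautological, theorem \ref{thmA} is a short deduction from their work and [Br2]. The main content of this paper is in the statements which hold for all $g$ and $n$.

Several ideas are borrowed. Restricting to the boundary by means of Harer's theorem is the method of Arbarello and Cornalba [A-C]. The filtration by the number of rational components is that of Graber and Vakil [G-V]. Symmetries of graphs were used to remove non-Tate cohomology in [CLPW], and our arguments on Chow groups follow the method of [Bel, CL1].

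\subsection{Detailed summary of results}
In section 2 we divide stable graphs into good graphs, critical graphs and the rest, and prove the restriction theorem. In section 3 we show that closed strata over good graphs have Tate motives. Section 4 treats the critical strata using Beilinson's Eisenstein symbol. It also contains the main step in the proof of the following complement, in which the degree is unrestricted.

\begin{thm}\label{thmD}
For all $g,n,k$, all models $X$ and all $A,B$, the part $W_{10}H^k(X;A,B)$ of weight at most $10$ is a mixed Tate motive over $\Z$. Its periods lie in $\MZV_5$.
\end{thm}

In section 5 we prove that $\Per_k$ is finite-dimensional. This section depends only on section 2, and uses no motives. The proofs of the four theorems are completed in section 6.

Note that the converse in theorem \ref{thmB} concerns motives. To conclude that some period outside the range is not a combination of multiple zeta values as a complex number, one would need the period conjecture. We do not determine generators of $\Per_k$ for $k\geq12$.

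Cohomology, Chow groups and motives have rational coefficients throughout. Stacks are over $\Q$ unless another base is mentioned.

\section{Boundary strata of $\Mb_{g,n}$ and of its blow-ups}

\subsection{Good and critical graphs}
Let $\Gamma$ be a stable graph of type $(g,n)$. For a vertex $v$, let $h_v$ be its genus, $l_v$ the number of loops at $v$, and $m_v$ the number of remaining half-edges at $v$, legs included. Set
$$\M_\Gamma=\prod_v\M_{h_v,2l_v+m_v}\ ,\qquad \N_{h,l,m}=[\M_{h,2l+m}/(\Z/2)^l]\ ,\qquad \N_\Gamma=\prod_v\N_{h_v,l_v,m_v}\ ,$$
where each factor $\Z/2$ exchanges the two ends of a loop. Curves with dual graph $\Gamma$ form the stratum $[\M_\Gamma/\Aut\Gamma]$. Its closure is the image of the gluing map $\xi_\Gamma:\Mb_\Gamma\to\Mb_{g,n}$. The normal bundle of $\xi_\Gamma$ is a sum of line bundles $\nu_e$ indexed by the edges, where $\nu_e$ is the tensor product of the tangent lines at the two ends of $e$.

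Put
$$\epsilon(v)=3(h_v+l_v)+2m_v\ ,\qquad
c(v)=\begin{cases}2h_v-2+2l_v+m_v&\hbox{if }h_v\geq1\ ,\\ 2l_v+m_v-3&\hbox{if }h_v=0\ .\end{cases}$$
We have $c(v)\geq0$, with equality only for trivalent vertices of genus $0$. Call these vertices \emph{trivial}. Summing over the vertices gives
\begin{equation}\label{cGamma}
c(\Gamma):=\sum_vc(v)=2g-2+n-\#\{v:h_v=0\}\ .
\end{equation}

\begin{defn}
The graph $\Gamma$ is \emph{good} if every vertex satisfies $h_v=0$ or $\epsilon(v)\leq24$. It is \emph{critical} if one vertex has $(h_v,l_v,m_v)=(1,0,11)$ and all the others are trivial.
\end{defn}

\begin{lem}\label{graphs}
\begin{enumerate}
\item Every vertex satisfies $\epsilon(v)\leq3g+2n$.
\item If $\Gamma$ is not good then $c(\Gamma)\geq11$, with equality only if $\Gamma$ is critical.
\item The function $c$ does not increase under degeneration. Degenerations of good graphs, and proper degenerations of critical graphs, are good.
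\item If $g\geq1$ and $3g+2n\geq25$, there is a critical graph of type $(g,n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Contract each connected component of $\Gamma\backslash v$ to a vertex $w$. Suppose that $w$ has genus $g_w$, carries $n_w$ legs, and is joined to $v$ by $e_w$ edges. Then
$$3g+2n-\epsilon(v)=\sum_w(3g_w-3+e_w+2n_w)\ ,$$
and each term is at least $\dim\M_{g_w,e_w+n_w}\geq0$.

(2) If $h_v\geq1$ then $\epsilon(v)=2c(v)+4-h_v-l_v$. So $\epsilon(v)\geq25$ forces $c(v)\geq11$, and equality forces $(h_v,l_v,m_v)=(1,0,11)$.

(3) The first claim follows from (\ref{cGamma}). Let $v'$ be a vertex of positive genus in a degeneration of $\Gamma$, lying over $v$. Then $h_v\geq1$. The vertices over $v$, with all edges between them, form a stable graph of type $(h_v+l_v,m_v)$, so $\epsilon(v')\leq\epsilon(v)$ by (1). Finally, a proper degeneration of a critical graph acquires a vertex of genus $0$. It has $c\leq10$ and is good by (2).

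(4) Write $g-1=2a+b$ with $b\in\{0,1\}$. To a vertex of genus $1$ attach the $n$ legs, $a$ vertices of genus $0$ by three edges each, and $b$ vertices of genus $1$ by one edge each. Its valence is $n+3a+b\geq11$. If this exceeds $11$, move all but ten of its half-edges to a new adjacent vertex of genus $0$. Now degenerate all the other vertices until they are trivial.
\end{proof}

\subsection{Strata of a model}
Let $X$ be a model. The blow-ups can be performed over $\Z$, so $X$ extends to a smooth proper stack over $\Z$ whose boundary has relative normal crossings. The \emph{strata} of $X$ are the connected components of the loci where a given number of branches of the boundary meet. We say that $X$ is \emph{simple} if all irreducible components of its boundary are smooth; the closures of the strata are then smooth. Any model is dominated by a simple one, obtained by blowing up the strict transforms of its closed strata in order of increasing dimension.

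\begin{lem}\label{toric}
Let $S$ be a stratum of $X$ lying over the stratum of $\Gamma$, and let $t=\dim S-\dim\M_\Gamma$.
\begin{enumerate}
\item $S$ has a finite \'etale cover which is a $\Gm^t$-torsor over $\N_\Gamma$.
\item Strata with $t=0$ exist over every $\Gamma$, and are closed in the preimage of the stratum of $\Gamma$.
\item Let $X$ be simple, $\Gamma$ critical and $t=0$. Then $S$ has coarse space $\M_{1,11}$. The normal bundle of any boundary component containing $S$ has first Chern class zero in $\CH^1(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the set of edges of $\Gamma$. Reversing a loop fixes every edge, so the $\nu_e$ descend to $\N_\Gamma$ and define a $\Gm^E$-torsor on it. In local coordinates adapted to the boundary the blow-ups are toric. They are described by an $\Aut\Gamma$-invariant subdivision of the orthant $\R_{\geq0}^E$. The reduced pull-back of $X$ to $\N_\Gamma$ is the bundle associated with our torsor and with the central fibre of this toric modification of $\mathbb A^E$. Its torus orbits correspond to the cones $\tau$ which meet the interior of the orthant. The orbit of $\tau$ is a torsor under a split torus of dimension $|E|-\dim\tau$, and is a finite \'etale cover of a stratum of $X$. Maximal cones give closed orbits. This proves (1) and (2).

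In case (3), $S=[\M_\Gamma/H]$, where $\M_\Gamma=\M_{1,11}$ and $H\subset\Aut\Gamma$ is the stabiliser of a maximal cone. Since $X$ is simple, the rays of this cone belong to distinct boundary components, so $H$ fixes each ray. It therefore fixes each edge. As the vertex of genus $1$ has no loops, $H$ acts trivially on $\M_{1,11}$. The normal bundles in question pull back to monomials in the $\nu_e$. These are torsion, because each cotangent line on $\M_{1,11}$ is the Hodge bundle, whose twelfth power is trivialised by $\Delta$.
\end{proof}

We write $c(S)=c(\Gamma)+t$. Let $T\subset X$ be the union of the strata lying over good graphs. It is closed by lemma \ref{graphs}, and every stratum outside $T$ has $c(S)\geq11$.

\subsection{Restriction to the deep strata}

\begin{lem}\label{harer}
For every local system $\mathbb L$ of $\Q$-vector spaces on a stratum $S$, we have $H^i_c(S,\mathbb L)=0$ for $i<c(S)$.
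\end{lem}

\begin{proof}
The orbifold $\M_{h,m}$ is a classifying space for the mapping class group. By Harer [Ha], this group has virtual cohomological dimension $m-3$ if $h=0$, and at most $4h-4+m$ if $h\geq1$. Hence $\M_\Gamma$ has no cohomology with local coefficients above degree $2\dim\M_\Gamma-c(\Gamma)$, while $\Gm^t$ has none above degree $t$. By lemma \ref{toric}, $S$ has none above degree $2\dim S-c(S)$. Now apply Poincar\'e duality.
\end{proof}

Let $u:X\backslash(A\cup B)\to X\backslash A$ and $j:X\backslash A\to X$ be the inclusions. All direct images being derived, put
\begin{equation}\label{Fdef}
\F=j_*u_!\Q\ ,\qquad\hbox{so that}\qquad H^k(X,\F)=H^k(X;A,B)\ .
\end{equation}
The cohomology sheaves of $\F$ lie in degrees $\geq0$ and are locally constant on the strata.

\begin{cor}\label{restrict}
Let $\mathcal K$ be any complex with these two properties. Let $Z\subset X$ be a closed union of strata, and suppose that $c(S)>k$ for every stratum $S$ outside $Z$. Then $H^i(X,\mathcal K)\to H^i(Z,\mathcal K)$ is bijective for $i<k$ and injective for $i=k$.
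\end{cor}

\begin{proof}
Filter $X\backslash Z$ by strata and $\mathcal K$ by its truncations. Lemma \ref{harer} gives $H^i_c(X\backslash Z,\mathcal K)=0$ for $i\leq k$.
\end{proof}

\section{Chow groups of the good strata}

\subsection{A generation property}
Say that a quotient stack $Y$ of finite type over $\Q$ has \emph{property} (P) if $\CH_*(Y)\to\CH_*(Y_\C)$ is surjective. Property (P) passes to open substacks, to vector bundles and projective bundles, and to images under proper surjective maps of Deligne--Mumford stacks. It holds for $Y$ if it holds for a closed substack and for its complement. These facts follow from the standard exact sequences. The next lemma is the usual decomposition of the diagonal (compare [Tot, \S4]).

\begin{lem}\label{kunneth}
Let $Y,Y'$ be Deligne--Mumford stacks with quasi-projective coarse spaces, and suppose that $Y$ has {\rm (P)}. Then $\CH_*(Y)\otimes\CH_*(Y')\to\CH_*(Y\times Y')$ is surjective. If $Y'$ has {\rm (P)} too, so does $Y\times Y'$.
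\end{lem}

\begin{proof}
Pass to coarse spaces. For the first claim we may assume that $Y'$ is integral. Embed its function field $F$ in $\C$. Since $\CH_*(Y_F)\to\CH_*(Y_\C)$ is injective, $\CH_*(Y)\to\CH_*(Y_F)$ is surjective. A class on $Y\times Y'$ therefore differs from some $\alpha\times[Y']$ by a class supported over a proper closed subset of $Y'$, and we conclude by Noetherian induction. For the second claim, spread out a cycle on $(Y\times Y')_\C$ to $Y\times Y'\times V$, where $V$ is a variety over $\Q$, and apply the first claim twice.
\end{proof}

We use the following known results. The Chow ring of $\M_{h,m}$ over $\C$ is generated by tautological classes for $h=0$, and in the range
\begin{equation}\label{table}
\begin{array}{c|cccccccc}
h&1&2&3&4&5&6&7&8\\ \hline
m\leq&10&10&11&11&7&5&3&0
\end{array}
\end{equation}
See [Bel] for $h=1$, [CL1] for $2\leq h\leq6$, [CLP2, theorem 1.10] for $h=7$, and [CL2] for $h=8$. Tautological classes are defined over $\Q$, so these stacks have (P).

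\subsection{Vertices with loops}

\begin{prop}\label{loops}
If $h=0$ or $3(h+l)+2m\leq24$, then $\N_{h,l,m}$ has {\rm (P)}.
\end{prop}

\begin{proof}
The case $h=0$ is clear. Otherwise $2l+m\leq16-2h$, so (\ref{table}) covers all $h\geq3$.

\emph{Genus one.} Here $3l+2m\leq21$. If $m=0$, then $l\leq7$ and $\N_{1,l,0}$ is a finite quotient of $\N_{1,l-1,2}$. It therefore suffices to treat all pairs with $m\geq1$ and $l+m\leq10$. Let $\E\to\M_{1,1}$ be the universal curve and $\E^{(2)}$ its symmetric square, and take products over $\M_{1,1}$. Then $\N_{1,l,m}$ is open in $(\E^{(2)})^l\times\E^{m-1}$, which is an iterated $\Pro^1$-bundle over $\E^{l+m-1}$. The latter is stratified by copies of $\M_{1,i}$ with $i\leq10$, so it has (P).

\emph{Genus two.} Here $3l+2m\leq18$. The pairs not covered by (\ref{table}) are
$$(l,m)=(4,3),\ (5,1),\ (6,0)\ .$$
Let $\Cu\to\M_2$ be the universal curve, $\Cu^{(2)}$ its symmetric square, $\J_d$ its relative Picard scheme of degree $d$, and $K$ the canonical class. Take products over $\M_2$. The stack $\Cu^i$ has (P) for $i\leq10$. For any $Y\to\M_2$,
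\begin{equation}\label{star}
\J_3\times Y\hbox{ has (P)}\quad\Longrightarrow\quad\Cu^{(2)}\times Y\hbox{ has (P)}\ .
\end{equation}
Indeed, $\J_3$ maps properly onto $\M_2$, and onto $\J_2$ by $L\mapsto2L-2K$. Moreover $\Cu^{(2)}$ is the disjoint union of the $\Pro^1$-bundle $|K|$ over $\M_2$ and an open substack of $\J_2$.

Let $\mathcal U\subset\J_3$ be the complement of the locus $\{L=K+p\}\cong\Cu$. For $(C,L)\in\mathcal U$, the pencils $|K|$ and $|L|$ have no base points. They map $C$ birationally onto a curve of bidegree $(3,2)$ in $Q=\Pro^1\times\Pro^1$. This curve has arithmetic genus $2$, so the map is an embedding, with normal bundle $3K+2L$ of degree $12$. By adjunction every smooth curve of this bidegree arises in this way. Thus $\mathcal U$ is the quotient of the space of such curves by $\mathrm{PGL}_2^2$.

Let $\mathcal V_i\subset\mathcal U\times\Cu^i$ be the open substack where $p_1,\ldots,p_i$ are distinct and
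$$H^1(C,3K+2L-p_1-\ldots-p_i)=0\ .$$
Since $H^1(Q,\mathcal O)=0$, such points impose independent conditions on curves of bidegree $(3,2)$. Replacing $\mathrm{PGL}_2^2$ by $\mathrm{SL}_2^2$, we see that a finite gerbe over $\mathcal V_i$ is open in a projective bundle over an open substack of $[Q^i/\mathrm{SL}_2^2]$. This last stack is an iterated projective bundle over $B\mathrm{SL}_2^2$, whose Chow ring is generated by Chern classes. So $\mathcal V_i$ has (P).

For $i\leq9$ the condition on $H^1$ is automatic. Hence $\J_3\times\Cu^i$ is stratified by $\Cu^{i+1}$ and copies of $\mathcal V_{i'}$ with $i'\leq i$, and has (P). By (\ref{star}), so does $\Cu^{(2)}\times\Cu^9$. This settles $(4,3)$ and $(5,1)$.

For $(6,0)$ it suffices, by (\ref{star}), to treat $R=\J_3\times(\Cu^{(2)})^5$. Write its points as $(L,D_1,\ldots,D_5)$. We already know that $R'=\J_3\times(\Cu^{(2)})^4$ has (P). The following three closed substacks of $R$ have (P):
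\begin{itemize}
\item the locus $L\notin\mathcal U$, which is a finite image of $\Cu^{(2)}\times\Cu^9$;
\item the locus where $\sum D_i$ is not reduced, which is a union of finite images of $\J_3\times\Cu^9$;
\item the locus where $D_5\sim K$ or $\sum D_i\sim2K+2L$, which is the disjoint union of a $\Pro^1$-bundle over $R'$ and a copy of an open substack of $R'$.
\end{itemize}
For $i=10$ the condition on $H^1$ says that $\sum p_i\not\sim2K+2L$. The complement of the three loci is therefore a finite image of an open substack of $\mathcal V_{10}$. Hence $R$ has (P).
\end{proof}

\begin{cor}\label{diagonal}
Let $X$ be simple, and let $Y\subset T$ be the closure of a stratum. Then the class of the diagonal in $\CH_*(Y\times Y)$ is a sum of products $\alpha_i\times\beta_i$.
\end{cor}

\begin{proof}
If $\Gamma$ is good, $\N_\Gamma$ has (P) by proposition \ref{loops} and lemma \ref{kunneth}. A $\Gm^t$-torsor is open in a vector bundle, so every stratum in $T$ has (P) by lemma \ref{toric}. Hence $Y$ has (P), and lemma \ref{kunneth} applies.
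\end{proof}

\section{Mixed Tate motives and the cusp form of weight 12}

\subsection{Recollections}
Let $\DM(Y)$ be the stable $\infty$-category of constructible motives on $Y$, with unit $\one$ and with its six operations [C-D]. It extends to Deligne--Mumford stacks by \'etale descent. Locally on its coarse space, a separated such stack is a quotient by a finite group, and direct image to the coarse space amounts to taking invariants. So proper base change remains valid, and the stack has the same motive as its coarse space (see also [Ch]).

Write $\RG(Y,\mathcal K)$ and $\RG_c(Y,\mathcal K)$ for the direct images in $\DM(\Q)$, omitting $\mathcal K$ when it is $\one$. There is an exact realisation functor to the derived category of Nori motives, compatible with the six operations [Tu]. We write $H^i(M)$ for the cohomology of the realisation of $M$. It has Betti, de Rham and $p$-adic realisations, and a weight filtration.

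Let $\DTM\subset\DM(\Q)$ be the thick subcategory generated by the $\one(i)$. We need three known facts.
\begin{enumerate}
\item[(T1)] $\DTM$ has a $t$-structure with heart $\MT(\Q)$, for which realisation is $t$-exact. Realisation is fully faithful on $\MT(\Q)$, and its image is closed under subobjects ([Le], [D-G, proposition 2.14]).
\item[(T2)] An object of $\MT(\Q)$ lies in $\MT(\Z)$ if, for every prime $p$, its $p$-adic realisation is unramified outside $p$ [D-G, proposition 1.8].
\item[(T3)] The periods of an object of $\MT(\Z)$ with weights in $[0,2w]$ lie in $\MZV_w$ ([Br2]; see also [De]).
\end{enumerate}
To explain the form of (T3), recall that the graded ring of motivic periods of $\MT(\Z)$ is isomorphic to $\mathcal O(U)[t,t^{-1}]$. Here $U$ is the unipotent radical of the motivic Galois group, and $t$ has period $2\pi i$. An object with weights in $[0,2w]$ has its periods in the part of $\mathcal O(U)[t]$ of degree at most $w$. Brown's theorem says that the motivic multiple zeta values span $\mathcal O(U)[t^2]$.

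\subsection{The good locus}
\emph{In the rest of this section $X$ is a simple model.} Formula (\ref{Fdef}) defines an object of $\DM(X)$, again denoted $\F$. By purity, and since the boundary components $D$ are transverse,
\begin{equation}\label{tensor}
\F\cong\bigotimes_{D\subset A}\Cone\big(\one_D(-1)[-2]\to\one\big)\otimes\bigotimes_{D\subset B}\Fib\big(\one\to\one_D\big)\ .
\end{equation}
The first product is $j_*\one$. The restriction to $D$ of the Gysin map $\one_D(-1)[-2]\to\one$ is the first Chern class of the normal bundle of $D$.

\begin{lem}\label{good}
\begin{enumerate}
\item For every closed union of strata $W\subset T$, the motive $\RG(W,\F)$ lies in $\DTM$.
\item The $p$-adic realisation of $H^k(X;A,B)$ is unramified outside $p$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{tensor}), $\F$ is an iterated extension of twists and shifts of the $\one_{D_J}$, where $D_J$ runs over the intersections of boundary components, including $X$ itself.

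For (1), Mayer--Vietoris reduces us to showing that $\RG(Y)\in\DTM$ when $Y\subset T$ is the closure of a stratum. Such a $Y$ is smooth and proper. By corollary \ref{diagonal}, the identity of $\RG(Y)$ factors through a finite sum of motives $\one(-i)[-2i]$.

For (2), the same description holds for $p$-adic sheaves over $\Z[1/p]$. Each $D_J$ is a smooth proper Deligne--Mumford stack over this base, so its cohomology sheaves on the base are lisse [B-E]. Hence so are those of $\F$.
\end{proof}

\subsection{The motive of $\M_{1,11}$}
Recall that $M_\Delta=H^{11}(\Mb_{1,11})$ has rank two and Hodge types $(11,0)$ and $(0,11)$. It is simple, and it maps isomorphically onto $W_{11}H^{11}(\M_{1,11})$. By [CLP1, theorem 1.1],
\begin{equation}\label{eleven}
H^{11}(\Mb_{g,n})=0\quad\hbox{for }g\neq1\ ,\qquad \dim H^{11}(\Mb_{1,n})=2\binom{n-1}{10}\ .
\end{equation}
The use of the sign character in the next proof is due to Consani and Faber [C-F].

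\begin{lem}\label{cusp}
There is a morphism $\mathsf S\to\RG_c(\M_{1,11})$ in $\DM(\Q)$ whose cone lies in $\DTM$, such that $H^{11}(\mathsf S)\cong M_\Delta$ and the map $H^{11}(\mathsf S)\to H^{11}(\M_{1,11})$ has a retraction.
\end{lem}

\begin{proof}
The fibre power $\E^{10}$ classifies curves of genus one with eleven points which may coincide. The group $\mathfrak S_{11}$ acts on it through its standard representation in $\mathrm{GL}_{10}(\Z)$. The complement of $\M_{1,11}$ is stratified by copies of $\M_{1,i}$ with $i\leq10$. Their motives lie in $\DTM$ by lemma \ref{good}, and each is fixed pointwise by a transposition. So the cone of
\begin{equation}\label{open}
\RG(\E^{10})\longrightarrow\RG(\M_{1,11})
\end{equation}
lies in $\DTM$, and (\ref{open}) is an isomorphism on the components of the sign character.

Let $\mathsf V$ be the relative motive $h^1(\E/\M_{1,1})$, placed in degree $0$. By [K\"u], $\Lambda^2\mathsf V=\one(-1)$, $\Lambda^3\mathsf V=0$, and the relative motive of $\E^{10}$ is $\bigoplus_q\Lambda^q(\mathsf V\otimes\Q^{10})[-q]$. This is a sum of twists and shifts of $\Sym^i\mathsf V$ with $i\leq10$. The only term with $i=10$ is $\Sym^{10}\mathsf V\otimes\Lambda^{10}\Q^{10}[-10]$, on which $\mathfrak S_{11}$ acts by the sign. For $i\leq9$, the motive $\RG(\M_{1,1},\Sym^i\mathsf V)[-i]$ is a summand of $\RG(\E^i)\in\DTM$. Consequently
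$$\mathsf P=\RG(\M_{1,1},\Sym^{10}\mathsf V)[-10]$$
is a direct summand of $\RG(\M_{1,11})$, with complement in $\DTM$.

By Eichler--Shimura, $\mathsf P$ has cohomology only in degree $11$, and the residue at the cusp gives an exact sequence
$$0\to M_\Delta\to H^{11}(\mathsf P)\to\Q(-11)\to0\ .$$
Beilinson [Bei] proved that the residue map on the motivic cohomology group $H^{11}_{\mathcal M}(\E^{10},\Q(11))$ is surjective. (He works with a level structure; take the trace to level one.) This gives a map $\one(-11)[-11]\to\mathsf P$ which splits the sequence. Let $\mathsf S'$ be its cone. The resulting map $\varphi:\RG(\M_{1,11})\to\mathsf S'$ has fibre in $\DTM$, and the composite $M_\Delta\to H^{11}(\M_{1,11})\to H^{11}(\mathsf S')$ is an isomorphism.

Let $\mathsf S\to\RG_c(\M_{1,11})$ be the Poincar\'e dual of $\varphi$. The composite $H^{11}(\mathsf S)\to H^{11}_c(\M_{1,11})\to M_\Delta$ is dual to the isomorphism just found. So it is an isomorphism, and $\varphi$ provides the retraction.
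\end{proof}

\subsection{Cohomology of degree eleven}

\begin{prop}\label{degree11}
We have $H^{11}(X;A,B)\cong M_\Delta^{\oplus a}\oplus M$ for some $a\geq0$ and some $M\in\MT(\Q)$. If $g\neq1$ then $a=0$.
\end{prop}

\begin{proof}
Let $Z$ be the union of $T$ and of the strata with $t=0$ over critical graphs. By lemmas \ref{graphs} and \ref{toric}, $Z$ is closed, each added stratum is open in $Z$, and the strata outside $Z$ have $c(S)\geq12$. By corollary \ref{restrict}, $H=H^{11}(X;A,B)$ embeds in $H^{11}(Z,\F)$.

The motive $\F$ vanishes on the strata contained in $B$. Let $S_1,\ldots,S_b$ be the other strata of $Z\backslash T$. By (\ref{tensor}) and lemma \ref{toric}(3),
$$\F|_{S_i}\cong\one\oplus\F_i\ ,$$
where $\F_i$ is a sum of motives $\one(-q)[-q]$ with $q\geq1$. Lemma \ref{harer} gives $H^{11}_c(S_i,\F_i)=0$. Since $S_i$ has coarse space $\M_{1,11}$, lemma \ref{cusp} provides maps
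$$N:=\bigoplus_{i=1}^b\big(\mathsf S\oplus\RG_c(S_i,\F_i)\big)\longrightarrow\bigoplus_{i=1}^b\RG_c(S_i,\F)\longrightarrow\RG(Z,\F)\ .$$
The cone of the first lies in $\DTM$. The cone of the second is $\RG(T,\F)$, which lies in $\DTM$ by lemma \ref{good}. So the cone $N'$ of the composite lies in $\DTM$, and we have an exact sequence
$$M_\Delta^{\oplus b}=H^{11}(N)\longrightarrow H^{11}(Z,\F)\longrightarrow H^{11}(N')\ .$$
Its first arrow has a retraction: restrict to the disjoint open sets $S_i$, project $\F|_{S_i}$ onto $\one$, and apply the retraction of lemma \ref{cusp}. Thus $H$ embeds in $M_\Delta^{\oplus b}\oplus H^{11}(N')$. The two summands have no simple subquotient in common, so $H$ is the sum of its intersections with them. The decomposition now follows from (T1).

The kernel of $H\to H^{11}(X\backslash A)$ is a quotient of $H^{10}(B\backslash A)$, whose Hodge types satisfy $p,q\leq10$. The kernel of $H^{11}(X\backslash A)\to H^{11}(\M_{g,n})$ is supported on a divisor, so its Hodge types satisfy $p,q\geq1$. Neither contains $M_\Delta$. Hence $M_\Delta^{\oplus a}$ embeds in $W_{11}H^{11}(\M_{g,n})$, which is a quotient of $H^{11}(\Mb_{g,n})$. This vanishes for $g\neq1$ by (\ref{eleven}).
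\end{proof}

\subsection{Cohomology of low weight}

\begin{prop}\label{weight10}
For every $k$, $W_{10}H^k(X;A,B)$ lies in $\MT(\Q)$.
\end{prop}

\begin{proof}
For a set $J$ of components of $B$, let $B_J$ be their intersection, with $B_\emptyset=X$. Consider the two cubical diagrams
$$K(J)=\RG(B_J,j_*\one)=\RG(B_J\backslash A)\ ,\qquad K'(J)=\RG(B_J\cap T,j_*\one)\ .$$
The total fibre of $K$ is $\RG(X,\F)$, and $K'$ takes values in $\DTM$ by lemma \ref{good}. By corollary \ref{restrict}, the map $K\to K'$ is bijective on $H^i$ for $i<10$ and injective on $H^{10}$. By (T1) we can therefore form in $\DTM$ the cube
$$K''=\Fib\big(\tau_{\leq10}K'\longrightarrow(H^{10}K'/H^{10}K)[-10]\big)\ .$$
Its realisation is the truncation $\tau_{\leq10}$ of the realisation of $K$. Let $N\in\DTM$ be its total fibre. We obtain a map from the realisation of $N$ to that of $\RG(X,\F)$. Its cone is an iterated extension of shifts of the groups $H^i(B_J\backslash A)$ with $i\geq11$. These have weights $\geq11$, because $B_J\backslash A$ is smooth. Hence $W_{10}H^k(N)\cong W_{10}H^k(X;A,B)$.
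\end{proof}

\section{Logarithmic strata and a finiteness theorem}

In this section $X=\Mb_{g,n}$, and $k$ is fixed. Let $Z\subset X$ be the union of the strata with $c(\Gamma)\leq k$, which is closed by lemma \ref{graphs}. A bound on the periods of each stratum of $Z$ would not suffice, since new periods can arise from extensions when strata are glued. We bound instead the comparison isomorphism of the whole diagram of strata.

\subsection{The diagram of strata}
We work with log stacks $Y$ over $\Z$ of the following kind. The underlying stack is a finite product of stacks $\Mb_{h,m}$. The log structure is the direct sum of the divisorial log structure of a union of boundary divisors, and of finitely many log structures of rank one, each given by a line bundle with its zero section. The characteristic monoids of $Y$ are free. Let $\pt$ denote the standard log point over $\Z$.

To $Y$ we attach three complexes in degrees $\geq0$. The complex $K_\dR(Y)$ computes the log de Rham cohomology of $Y_\Q$. The complex $K_\Be(Y)$ computes the rational cohomology of the Kato--Nakayama space $Y^{\log}$. The complex $K_\C(Y)$ computes the hypercohomology on $Y^{\log}$ of the de Rham complex with logarithms adjoined. By [K-N, theorem 0.2(2)] and GAGA, the natural maps
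\begin{equation}\label{comparison}
K_\dR(Y)\otimes\C\longrightarrow K_\C(Y)\longleftarrow K_\Be(Y)\otimes\C
\end{equation}
are quasi-isomorphisms. We define the complexes by Godement resolutions on the coarse topological spaces, which is legitimate in characteristic zero. Then (\ref{comparison}) is strictly functorial for isomorphism classes of log morphisms.

Give $X$ the divisorial log structure of $A$, and let $Y_\Gamma$ be $\Mb_\Gamma$ with the log structure pulled back by $\xi_\Gamma$. It is of the above kind, with one summand of rank one, given by $\nu_e$, for each edge $e$ whose boundary branch lies in $A$. The complex $K_\Be(Y_\Gamma)$ computes the cohomology of $\Mb_\Gamma$ with coefficients in $\xi_\Gamma^*j_*\Q$.

Let $\G$ be a skeleton of the category of stable graphs of type $(g,n)$, whose morphisms are the contractions, including isomorphisms. It is a finite category, and a contraction $\Gamma'\to\Gamma$ induces $Y_{\Gamma'}\to Y_\Gamma$. For a closed union of strata $W$, let $\G_W$ be the full subcategory of graphs whose stratum lies in $W$. For a functor $K$ as above, set
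$$\Phi_W(K)=\Fib\Big(\mathop{\mathrm{Rlim}}_{\Gamma\in\G_W}K(Y_\Gamma)\longrightarrow\mathop{\mathrm{Rlim}}_{\Gamma\in\G_{W\cap B}}K(Y_\Gamma)\Big)\ .$$

\begin{lem}\label{descent}
The de Rham and Betti realisations of $H^k(X;A,B)$ embed in $H^k\Phi_Z(K_\dR)$ and $H^k\Phi_Z(K_\Be)$, compatibly with the comparison isomorphisms.
\end{lem}

\begin{proof}
Let $\mathcal K$ be a complex of sheaves on $X(\C)$. We claim that
$$\mathcal K|_W\longrightarrow\mathop{\mathrm{Rlim}}_{\Gamma\in\G_W}\xi_{\Gamma*}\xi_\Gamma^*\mathcal K$$
is a quasi-isomorphism. The fibre of the finite map $\xi_\Gamma$ over a curve with dual graph $\Gamma_0$ is the set $\Hom(\Gamma_0,\Gamma)$. So the stalk on the right is the cohomology, with constant coefficients in the stalk of $\mathcal K$, of the category of arrows from $\Gamma_0$ to objects of $\G_W$. This category has an initial object if $\Gamma_0\in\G_W$, and is empty otherwise. This proves the claim.

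Since $A$ and $B$ are transverse, $\F=\Fib(j_*\Q\to(j_*\Q)|_B)$. It follows that $H^k\Phi_W(K_\Be)=H^k(W,\F)$. Take $W=X$ and restrict the diagram to $X\backslash A$. This does not change the cohomology of any term. The log structures become trivial, and by the claim the diagram becomes a smooth simplicial resolution of the pair $(X\backslash A,B\backslash A)$. So $H^k\Phi_X$, applied to (\ref{comparison}), gives the usual realisations of $H^k(X;A,B)$ and their usual comparison. Finally, $H^k\Phi_X\to H^k\Phi_Z$ is injective on the Betti side by corollary \ref{restrict}, and hence on the de Rham side too.
\end{proof}

\subsection{A category independent of $g$ and $n$}
If $c(\Gamma)\leq k$, then $\Gamma$ has at most $k$ non-trivial vertices, and their genus and valence are bounded in terms of $k$. A trivial vertex contributes a factor $\Mb_{0,3}=\mathrm{Spec}\,\Z$. An edge with both ends at trivial vertices has trivial $\nu_e$, so it contributes a factor $\pt$ or nothing. Thus there is a finite set $\mathcal Y$ of log stacks, depending only on $k$, such that
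\begin{equation}\label{core}
Y_\Gamma\cong Y\times\pt^J\qquad\hbox{for some }Y\in\mathcal Y\hbox{ and some finite set }J\ .
\end{equation}

Let $\Cat$ be the category whose objects are the $Y\times\pt^J$. Its morphisms are the isomorphism classes of log morphisms $f$ over $\Z$ which satisfy two conditions:
\begin{enumerate}
\item[(i)] the underlying morphism is a product of gluing maps, where factors $\Mb_{0,3}$ are omitted, and factors and markings may be permuted;
\item[(ii)] at each geometric point, $f$ maps the basis of the characteristic monoid of the target injectively into that of the source.
\end{enumerate}
Both conditions are stable under composition. For all $g$, $n$ and $A$, a choice of isomorphisms (\ref{core}) makes $\Gamma\mapsto Y_\Gamma$ a functor $\G_Z\to\Cat$.

\begin{lem}\label{finitehom}
The sets of morphisms in $\Cat$ are finite. For each object $Y'$ there is an integer $r$ such that every morphism $Y\times\pt^J\to Y'$ factors through a projection onto $Y\times\pt^{J'}$, with $J'\subset J$ and $|J'|\leq r$.
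\end{lem}

\begin{proof}
There are finitely many underlying morphisms by (i). There are finitely many maps of characteristic sheaves by (ii), these sheaves being constructible. Two morphisms which agree in both respects differ by a homomorphism from the pulled-back characteristic sheaf of the target to $\mathcal O^\times$. Such a homomorphism is determined on the open stratum of the source. There the sheaf is generated by finitely many sections which extend globally: they come from the summands of rank one of the target and from edges of the gluing graphs. Their images are global units on a product of stacks $\Mb_{h,m}$ over $\Z$, and so equal $\pm1$. This proves finiteness.

For the second claim, let $r$ be the largest rank of a characteristic monoid of $Y'$. The component of the map of characteristic sheaves with values in the constant sheaf $\mathbb N^J$ is determined at the generic point. By (ii) it involves a set $J'$ of at most $r$ coordinates. The morphism then factors through $Y\times\pt^{J'}$.
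\end{proof}

A \emph{$\Cat$-module} is a contravariant functor $M$ from $\Cat$ to $\Q$-vector spaces. For each $Y\in\mathcal Y$, the projections make $J\mapsto M(Y\times\pt^J)$ an FI-module, that is, a functor on finite sets and injections. Call $M$ \emph{finite} if these FI-modules are finitely generated. The theorem of Church, Ellenberg and Farb [CEF, theorem 1.3] states that a submodule of a finitely generated FI-module over $\Q$ is finitely generated. So finite $\Cat$-modules are closed under submodules, quotients and extensions.

\begin{lem}\label{resolution}
There is a quasi-isomorphism of complexes of $\Cat$-modules $P\to\tau_{\leq k}K_\dR$, where $P^i=0$ for $i>k$ and each $P^i$ is a finite sum of representable modules $\Q[\Hom(-,Y')]$.
\end{lem}

\begin{proof}
Representable modules are projective, and are finite by lemma \ref{finitehom}. Since $\mathcal Y$ is finite, every finite module is a quotient of a finite sum of them. The modules $H^iK_\dR$ are finite, by the K\"unneth formula
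$$H^i_\dR(Y\times\pt^J)=\bigoplus_{q\leq i}H^{i-q}_\dR(Y)\otimes\Lambda^q\Q^J\ .$$
The usual construction of a projective resolution, by descending induction on the degree, therefore requires only finitely many generators at each step.
\end{proof}

\subsection{The finiteness theorem}

\begin{prop}\label{finite}
There is a finite-dimensional $\Q$-subspace $V\subset\C$, depending only on $k$, which contains the periods of $H^k(\Mb_{g,n};A,B)$ for all $g,n,A,B$.
\end{prop}

\begin{proof}
The complex $P$ of lemma \ref{resolution} is bounded above and consists of projectives. So the map $P\to K_\dR\to K_\C$ lifts up to homotopy to a map of complexes of $\Cat$-modules
$$\gamma:P\longrightarrow K_\Be\otimes\C\ .$$
The target vanishes in negative degrees, and $P^0,\ldots,P^k$ have finitely many generators. The image of each generator is a finite sum of tensors. Hence $\gamma$ takes values in $K_\Be\otimes V$ for some finite-dimensional $\Q$-subspace $V\subset\C$. The choice of $V$ involves only the category $\Cat$.

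Now fix $g,n,A,B$. Restriction along $\G_Z\to\Cat$ makes $\Phi_Z$ a triangulated functor on the bounded below derived category of $\Cat$-modules. It commutes with tensor products by vector spaces, since $\G_Z$ is finite. It preserves the property of having cohomology only in degrees $>k$, so $H^k\Phi_Z(P)=H^k\Phi_Z(K_\dR)$. The comparison map on this group is $H^k\Phi_Z(\gamma)$, and takes values in $H^k\Phi_Z(K_\Be)\otimes V$.

Let $H_\dR$ and $H_\Be$ be the two realisations of $H^k(\Mb_{g,n};A,B)$. By lemma \ref{descent}, the comparison sends $H_\dR$ into
$$(H_\Be\otimes\C)\cap\big(H^k\Phi_Z(K_\Be)\otimes V\big)=H_\Be\otimes V\ .\qedhere$$
\end{proof}

\section{The periods of $\Mb_{g,n}$}

\subsection{Proof of the main theorem}\label{sectmain}
We prove theorem \ref{thmA} on an arbitrary model $X$, together with the implication $(1)\Rightarrow(2)$ of theorem \ref{thmB}.

Choose a simple model $\pi:X'\to X$. Put $A'=\pi^{-1}A$, and let $B'$ be the union of the components of $\pi^{-1}B$ not contained in $A'$. The map $\Q\to\pi_*\Q$ has a retraction, since $\pi$ is a proper birational map of smooth stacks. By the projection formula, $H^k(X;A,B)$ embeds in $H^k(X';A',B')$. By (T1) and (T2), we may assume that $X$ is simple.

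Write $H=H^k(X;A,B)$. In case (a), every graph is good by lemma \ref{graphs}(1). So $T=X$, and $H\in\MT(\Q)$ by lemma \ref{good}. If $k\leq10$, then $H$ embeds in $H^k(T,\F)$ by corollary \ref{restrict}, so $H\in\MT(\Q)$ by lemma \ref{good} and (T1). If $k=11$ and $g\geq2$, the same conclusion is given by proposition \ref{degree11}. The remaining cases follow from Poincar\'e duality:
\begin{equation}\label{duality}
H^{2\ell-k}(X;B,A)\cong H^k(X;A,B)^\vee(-\ell)\ .
\end{equation}

By lemma \ref{good}(2) and (T2), $H$ lies in $\MT(\Z)$. Its weights lie in $[0,2\min(k,\ell)]$, by Deligne's bounds on Hodge types and the long exact sequence of the pair. By (T3) its periods lie in $\MZV_{\min(k,\ell)}$. This proves theorem \ref{thmA}. The same argument, starting from proposition \ref{weight10}, proves theorem \ref{thmD}. \qed

\subsection{Odd weights outside the range}
The implication $(2)\Rightarrow(3)$ of theorem \ref{thmB} is clear. Suppose that (1) fails. We must find a group $H^k(X;A,B)$ with an odd weight. We have $g\geq1$ and $3g+2n\geq25$. By (\ref{duality}) we may assume that $11\leq k\leq\ell$. Put $r=\ell-11$.

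If $k=11$, then $g=1$ and $n\geq11$. We take $H^{11}(\Mb_{1,n})$, which is non-zero by (\ref{eleven}). From now on $k\geq12$, so $r\geq1$.

If $r=1$, then $(g,n,k)=(1,12,12)$. Let $B$ be the whole boundary of $\Mb_{1,12}$. It has $66$ components isomorphic to $\Mb_{1,11}$, whose interiors are disjoint open subsets of $B$. Since $H^{11}_c(\M_{1,11})$ maps onto $M_\Delta$, the group $H^{11}(B)$ maps onto $M_\Delta^{\oplus66}$. But $\dim H^{11}(\Mb_{1,12})=22$. So the weight $11$ occurs in $H^{12}(\Mb_{1,12};\emptyset,B)$.

Let $r\geq2$, and take a simple model $X$. By lemmas \ref{graphs}(4) and \ref{toric}, it has a stratum $S$ with $t=0$ over a critical graph. Its closure $Y$ is smooth and proper of dimension $11$. The group $H^{11}(Y)$ maps onto $W_{11}H^{11}(S)=M_\Delta$, so $b=\dim H^{11}(Y)$ is positive. For $i\leq10$, lemma \ref{harer} embeds $H^i(Y)$ in $H^i(Y\backslash S)$, which has even weights because $Y\backslash S\subset T$. By purity and Poincar\'e duality, $H^{11}(Y)$ is the only odd cohomology of $Y$.

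The normal bundle of $Y$ is a sum $L_1\oplus\ldots\oplus L_r$, indexed by the boundary components which contain $Y$. Let $X'$ be the blow-up of $X$ along $Y$, with exceptional divisor $D=\Pro(L_1\oplus\ldots\oplus L_r)$. If $k=11+2i$ is odd, then $1\leq i\leq r-1$, and $H^k(X')$ contains $H^{11}(Y)(-i)$.

If $k=12+2i$ is even, then $0\leq i\leq r-2$. Put $L'=L_3\oplus\ldots\oplus L_{i+2}$, which has rank $i$, and consider the closed strata
$$Y_1=\Pro(L_1\oplus L')\ ,\qquad Y_2=\Pro(L_2\oplus L')$$
of $X'$. By the projective bundle formula, each of $H^{k-1}(D)$, $H^{k-1}(Y_1)$ and $H^{k-1}(Y_2)$ has dimension $b$, and $H^{k-1}(Y_1\cap Y_2)=0$. Thus $H^{k-1}(Y_1\cup Y_2)$ maps onto $H^{k-1}(Y_1)\oplus H^{k-1}(Y_2)$, which is pure of weight $k-1$ and of dimension $2b$. The restriction map from $H^{k-1}(X')$ factors through $H^{k-1}(D)$, so it has rank at most $b$. It follows that the odd weight $k-1$ occurs in $H^k_c(X'\backslash(Y_1\cup Y_2))$.

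Blow up $Y_1\cap Y_2$, and then the strict transforms of $Y_1$ and $Y_2$. In the resulting model $X''$, the preimage of $Y_1\cup Y_2$ is a union $B$ of boundary divisors, and the last group is $H^k(X'';\emptyset,B)$. This completes the proof of theorem \ref{thmB}. \qed

\begin{rem}
None of the numbers $24$, $10$, $11$ in theorem \ref{thmA} is an artefact of the blow-ups. For $24$, this follows from [CLPW, theorem 1.5] on taking $A$ to be the whole boundary. For $10$, it follows from (\ref{eleven}). For $11$, let $g\geq2$ and $n\geq11$, and let $B\cong\Mb_{1,11}\times\Mb_{g-1,n-9}$ be a boundary divisor of $\Mb_{g,n}$. Then $M_\Delta\subset H^{11}(B)$ embeds in $H^{12}(\Mb_{g,n};\emptyset,B)$, by (\ref{eleven}).
\end{rem}

\subsection{The spaces $\Per_k$}
It remains to prove theorem \ref{thmC}. Finite-dimensionality follows from proposition \ref{finite}, applied in each degree up to $k$. Theorem \ref{thmA} gives $\Per_k\subset\MZV_k$ for $k\leq10$. Proposition \ref{degree11} and the argument of \S\ref{sectmain} give $\Per_{11}\subset\MZV_{11}+\Per_\Delta$. By definition, $\Per_\Delta\subset\Per_{11}$.

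We finally check that $\MZV_k\subset\Per_k$ for all $k$. The space $\MZV_k$ is spanned by numbers $\zeta$ and $2\pi i\,\zeta$, where $\zeta$ is $1$ or a multiple zeta value. This follows from $(2\pi i)^2=-24\,\zeta(2)$ and the shuffle product. If $\zeta$ has weight $w$, it is a period of some $H^w(\Mb_{0,w+3};A,B)$ by [G-M].

To obtain $2\pi i\,\zeta$, identify $\Mb_{0,4}$ with $\Pro^1$, and consider a gluing map
$$\iota:\Mb_{0,w+3}\times\Pro^1\longrightarrow\Mb_{0,w+5}\ .$$
It has a left inverse $f$ given by two forgetful maps. Let $A'$ be the preimage under $f$ of $(A\times\Pro^1)\cup(\Mb_{0,w+3}\times\{0,\infty\})$. For each component $D$ of $B$ there is a boundary divisor $D'$ with $\iota^{-1}D'=D\times\Pro^1$. It satisfies $f(D')\subset D\times\Pro^1$ and is not contained in $A'$. Let $B'$ be the union of these divisors. Then $\iota$ and $f$ exhibit $H^w(\Mb_{0,w+3};A,B)\otimes H^1(\Gm)$ as a direct summand of $H^{w+1}(\Mb_{0,w+5};A',B')$. So $2\pi i\,\zeta\in\Per_{w+1}$. \qed

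\section{Bibliography}

\begin{itemize}
\item[{[A-C]}] E. Arbarello, M. Cornalba, {\it Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES {\bf 88} (1998), 97--127.
\item[{[BPP]}] P. Banks, E. Panzer, B. Pym, {\it Multiple zeta values in deformation quantization}, Invent. Math. {\bf 222} (2020), 79--159.
\item[{[Bei]}] A. Beilinson, {\it Higher regulators of modular curves}, Contemp. Math. {\bf 55} (1986), 1--34.
\item[{[Bel]}] P. Belorousski, {\it Chow rings of moduli spaces of pointed elliptic curves}, thesis, University of Chicago (1998).
\item[{[B-E]}] T. van den Bogaart, B. Edixhoven, {\it Algebraic stacks whose number of points over finite fields is a polynomial}, Progr. Math. {\bf 239} (2005), 39--49.
\item[{[Br1]}] F. Brown, {\it Multiple zeta values and periods of moduli spaces $\Mb_{0,n}$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 371--489; arXiv:math/0606419.
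\item[{[Br2]}] F. Brown, {\it Mixed Tate motives over $\Z$}, Ann. of Math. {\bf 175} (2012), 949--976.
\item[{[CL1]}] S. Canning, H. Larson, {\it On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.
\item[{[CL2]}] S. Canning, H. Larson, {\it The Chow rings of the moduli spaces of curves of genus 7, 8, and 9}, J. Algebraic Geom. {\bf 33} (2024).
\item[{[CLP1]}] S. Canning, H. Larson, S. Payne, {\it The eleventh cohomology group of $\overline{\mathcal M}_{g,n}$}, Forum Math. Sigma {\bf 11} (2023).
\item[{[CLP2]}] S. Canning, H. Larson, S. Payne, {\it Extensions of tautological rings and motivic structures in the cohomology of $\overline{\mathcal M}_{g,n}$}, arXiv:2307.08830.
\item[{[CLPW]}] S. Canning, H. Larson, S. Payne, T. Willwacher, {\it Moduli spaces of curves with polynomial point counts}, arXiv:2410.19913.
\item[{[Ch]}] U. Choudhury, {\it Motives of Deligne--Mumford stacks}, Adv. Math. {\bf 231} (2012).
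\item[{[CEF]}] T. Church, J. Ellenberg, B. Farb, {\it FI-modules and stability for representations of symmetric groups}, Duke Math. J. {\bf 164} (2015), 1833--1910.
\item[{[C-D]}] D.-C. Cisinski, F. D\'eglise, {\it Triangulated categories of mixed motives}, Springer (2019).
\item[{[C-F]}] C. Consani, C. Faber, {\it On the cusp form motives in genus 1 and level 1}, Adv. Stud. Pure Math. {\bf 45} (2006).
\item[{[De]}] P. Deligne, {\it Multiz\^etas, d'apr\`es Francis Brown}, S\'em. Bourbaki, Ast\'erisque {\bf 352} (2013).
\item[{[D-G]}] P. Deligne, A. B. Goncharov, {\it Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 38} (2005), 1--56.
\item[{[G-M]}] A. B. Goncharov, Yu. I. Manin, {\it Multiple $\zeta$-motives and moduli spaces $\overline{\mathcal M}_{0,n}$}, Compositio Math. {\bf 140} (2004), 1--14.
\item[{[G-V]}] T. Graber, R. Vakil, {\it Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. {\bf 130} (2005), 1--37.
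\item[{[Ha]}] J. Harer, {\it The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. {\bf 84} (1986), 157--176.
\item[{[K-N]}] K. Kato, C. Nakayama, {\it Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\C$}, Kodai Math. J. {\bf 22} (1999), 161--186.
\item[{[K\"u]}] K. K\"unnemann, {\it On the Chow motive of an abelian scheme}, Proc. Sympos. Pure Math. {\bf 55}, part 1 (1994), 189--205.
\item[{[Le]}] M. Levine, {\it Tate motives and the vanishing conjectures for algebraic $K$-theory}, in Algebraic $K$-theory and algebraic topology, Kluwer (1993), 167--188.
\item[{[P-W]}] S. Payne, T. Willwacher, {\it Polynomial point counts for moduli spaces of curves with marked points}, arXiv:2609.06264.
\item[{[Tos]}] R. Tosi, {\it Periods of hyperplane arrangements and multiple polylogarithms}, arXiv:2602.24126.
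\item[{[Tot]}] B. Totaro, {\it The motive of a classifying space}, Geom. Topol. {\bf 20} (2016), 2079--2133.
\item[{[Tu]}] S. Tubach, {\it On the Nori and Hodge realisations of Voevodsky motives}, Compositio Math. {\bf 161} (2025).
\end{itemize}

\end{document}
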